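\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\def\E{\mathbb E}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cR{{\mathcal R}}
\def\vt{\vartheta}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{Def}{Definition}
\newtheorem{Prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{Theo}{Theorem}

\begin{document}

\title[Optimal rates in the EGARCH(1,1) model]{Optimal rates of estimation in the EGARCH(1,1) model, with or without invertibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study how fast a stationary EGARCH(1,1) model can be estimated when no invertibility is assumed. Let $V$ be the derivative of the volatility filter along the true path and let $\kappa$ be the modulus of the nonzero root of $\E|V|^s=1$. If the model is locally invertible, or non invertible with a monotone filter, the local minimax rate for its three dynamic parameters is $n^{-\max(1/2,1/\kappa)+o(1)}$. On the boundary of invertibility the rate is faster than any power of $n$. In the other non invertible models it is faster than $1/n$; its exponent is $1/\kappa$ if $\kappa\le1/2$ and lies in $[1/\kappa,2]$ otherwise. A single likelihood based estimator attains the optimal exponent in all these cases. A second estimator attains the exponent $1/\kappa$ without using the law of the innovations.
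\end{abstract}

\section{Introduction}\label{sec:intro}

Among the descendants of the ARCH and GARCH models \cite{engle,bollerslev}, the EGARCH model of Nelson \cite{nelson} is a standard way of letting good and bad news act differently on the volatility. Its first order version reads
\begin{equation}\label{eq:egarch}
X_t=\sigma_tZ_t,\qquad \log\sigma_{t+1}^2=\alpha+\beta\log\sigma_t^2+\gamma Z_t+\delta|Z_t|,
\end{equation}
where the $Z_t$ are independent and identically distributed (iid), centered, with unit variance. It has a stationary solution whenever $|\beta|<1$. To compute a likelihood one substitutes $X_t/\sigma_t$ for $Z_t$ and runs the filter
\begin{equation}\label{eq:filter}
\log\hat\sigma_{t+1}^2=\alpha+\beta\log\hat\sigma_t^2+(\gamma X_t+\delta|X_t|)/\hat\sigma_t .
\end{equation}
The model is called invertible when this recursion forgets its initial value. Along the true log-volatility its derivative is
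\[
V_t=\beta-(\gamma Z_t+\delta|Z_t|)/2,
\]
and $\lambda=\E\log|V_0|$ is the corresponding Lyapunov exponent.\\

The likelihood theory of \eqref{eq:egarch} has been built on invertibility. Straumann and Mikosch \cite{sm} assume a contraction that is uniform in the state and in the parameter. Wintenberger \cite{w} removes the uniformity in the parameter and proves the consistency of a stabilized Quasi Maximum Likelihood Estimator (QMLE). He obtains its asymptotic normality under a moment assumption whose main part is $\E V_0^2<1$. His method is extended to observation driven models in \cite{bgkw}, and higher order invertibility conditions are discussed in \cite{mm}. For $\beta>0$ and $\delta\ge|\gamma|$, Sorokin \cite{sorokin} shows that the filter recovers the volatility if $\lambda<0$ and does not if $\lambda>0$; see also \cite{ct}. He asks what becomes of estimators such as the QMLE in the second case. The Whittle estimator of \cite{zaffaroni} and the moment estimator of \cite{hl} avoid the filter and converge at the rate $n^{-1/2}$. To our knowledge, no likelihood based estimator has been proved consistent when $\lambda>0$, and the best possible rate is unknown once $\E V_0^2>1$.\\

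We show that the instability of the filter makes estimation easier. Put $\mu=\alpha/(1-\beta)$ and $b_\pm=(\delta\pm\gamma)e^{-\mu/2}$. The level $\mu$ acts as a scale parameter of the innovations and cannot be estimated faster than $n^{-1/2}$. The dynamics is carried by $\vt=(\beta,b_+,b_-)$. Let $\kappa$ be the modulus of the nonzero root $s$ of $\E|V_0|^s=1$. Call the filter \emph{monotone} if $V_0$ has constant sign, and \emph{folded} otherwise. We prove that the local minimax rate for $\vt$ is $n^{-a^*+o(1)}$, where $a^*$ is as follows.
\begin{center}
\medskip
\begin{tabular}{l|l}
regime & optimal exponent\\ \hline
$\lambda<0$ & $a^*=\max(1/2,1/\kappa)$\\
$\lambda=0$ & $a^*=\infty$\\
$\lambda>0$, monotone & $a^*=\max(1/2,1/\kappa)$\\
$\lambda>0$, folded, $\kappa\le1/2$ & $a^*=1/\kappa$\\
$\lambda>0$, folded, $1/2<\kappa<1$ & $1/\kappa\le a^*\le2$
\end{tabular}
\medskip
\end{center}
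The list is exhaustive. In particular $a^*=1/2$ if and only if $\E V_0^2\le1$ or $\E V_0^{-2}\le1$. Thus, among locally invertible models, the moment condition of \cite{w} marks the exact end of the root-$n$ regime. In a linear MA(1) model a faster rate appears at the unit root \cite{dd}; here it holds on an open set and varies with the parameter. For instance, with Gaussian innovations and $(\beta,\gamma,\delta)=(0.98,-0.2,-0.05)$ one finds $\E V_0^2\approx1.01$ and $\E|V_0|\approx1.00$, so that $\beta$ can be estimated at a rate close to $1/n$.

One estimator attains $a^*$ in every line of the table, the last one included. It integrates the likelihood over the initial value of the filter and needs no stability constraint on the parameter set. The same likelihood gives asymptotically optimal density forecasts. When $\delta>-|\gamma|$, the exponent $1/\kappa$ is also attained by an estimator that does not depend on the law of the innovations.\\

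The mechanism is the following. A stretch of time during which the filter contracts by a factor $\epsilon$, followed by one during which it expands by a factor $1/\epsilon$, has probability about $\epsilon^\kappa$. When $\lambda<0$ the expansion is the rare part, and $\kappa$ is the tail index of Kesten and Goldie \cite{kesten,goldie} for the derivative of the filter with respect to the parameter. When $\lambda>0$ the contraction is the rare part. The contraction erases the initial value, and the expansion turns an error $\epsilon$ on $\vt$ into a visible one. Conversely, in the absence of such stretches and of close approaches to the fold, the true path is shadowed, in the sense of \cite{bowen}, by a path of the wrong model with almost the same likelihood. For $\lambda>0$ this path is built backwards and a Jacobian appears, as for non invertible linear moving averages \cite{lr}. The passage from tests to estimators follows Le Cam \cite{lecam} and the theory of tempered posteriors \cite{wh,zhang,bpy}.

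The results have three limits. They concern exponents, and we give no limit law. The innovations have tails lighter than exponential. In the last line of the table we do not find the value of $a^*$.\\

Section \ref{sec:prel} sets up the model and the exponents. Section \ref{sec:main} contains the main theorem and its application to forecasting. Its two ingredients are proved in Sections \ref{sec:lower} and \ref{sec:words}, and the latter also treats unknown innovations. Technical lemmas are proved in Section \ref{sec:pr}.

\section{Preliminaries}\label{sec:prel}

\subsection{The model}
The following assumption on the density $f$ of $Z_0$ is in force throughout.
\begin{description}
\item[(F)] $f$ is positive and continuous on $\R$, of class $C^2$ on $\R\setminus\{0\}$, and there are $1<\nu\le\nu'$ and $C>0$ such that
\[
f(z)\le Ce^{-|z|^\nu/C},\qquad |z(\log f)'(z)|+|z^2(\log f)''(z)|\le C(1+|z|^{\nu'}).
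\]
\end{description}
It implies $f(z)\ge c\exp(-C|z|^{\nu'})$. It holds for the Gaussian law and for the generalized error distributions of \cite{nelson} with shape larger than one.

Set $g_t=\log\sigma_t^2-\mu$ and $\xi_t=e^{\mu/2}Z_t$. The $\xi_t$ are iid with density $f_\mu(x)=e^{-\mu/2}f(xe^{-\mu/2})$. For $u=(u_0,u_+,u_-)\in\R^3$ write $w_u(x)=u_+x^++u_-x^-$, where $x^\pm=\max(\pm x,0)$. Then \eqref{eq:egarch} becomes
\begin{equation}\label{eq:model}
X_t=e^{g_t/2}\xi_t,\qquad g_{t+1}=\beta g_t+W_t,\qquad W_t=w_\vt(\xi_t),
\end{equation}
and $V_t=\beta-W_t/2$. The parameter is $\theta=(\mu,\vt)$. It ranges over an arbitrary compact set $\Theta\subset\R\times(-1,1)\times\R^2$, and we put $\beta_*=\max_\Theta|\beta|$. We fix an interior point $\theta_0$ of $\Theta$ which is non degenerate:
\begin{description}
\item[(ND)] $\beta_0\ne0$ and $|\gamma_0|\ne|\delta_0|$, that is, no coordinate of $\vt_0$ vanishes.
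\end{description}
The letters $c,C$ denote positive constants that may change from line to line.

We use three laws for $(X_t)_{t\ge1}$. Under $\P_{\theta,g}$ the initial value is $g_1=g$. Under $\P_\theta$ it has the stationary law $\pi_\theta$, and under $\Q_\theta$ it has the standard normal density $\varphi$. The total variation distance between two laws of $(X_1,\dots,X_n)$ is denoted by $d_n$. By {\bf (F)} and Jensen's inequality, $\E\exp(c|\sum_j\beta^jW_{t-j}|^\nu)$ is bounded on $\Theta$. Hence, under $\P_\theta$ and under $\P_{\theta,g}$ with $|g|\le L/2$,
\begin{equation}\label{eq:tail}
\P\Big(\max_{t\le n}|g_t|\vee|\xi_t|>L\Big)\le Cn\exp(-cL^\nu).
\end{equation}
We fix $r\in(1/\nu,1)$ and, unless stated otherwise, $L=L_n=(\log n)^r$. The bound \eqref{eq:tail} then tends to $0$, while $e^{L\log L}=n^{o(1)}$.

\begin{lem}\label{lem:stat}
For $\theta$ near $\theta_0$ the law $\pi_\theta$ has a density $\pi_\theta(y)$, jointly continuous in $(\theta,y)$. Let $\theta_n\to\theta_0$. Then $\pi_{\theta_n}\to\pi_{\theta_0}$ in total variation. So does the law of $g_{t_n}$ under $\P_{\theta_n,g}$ if $t_n\to\infty$, uniformly for bounded $g$. Finally, $\Q_{\theta_n}(A_n)\to0$ implies $\P_{\theta_n}(A_n)\to0$.
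\end{lem}

\subsection{Invertible and non invertible models}
A \emph{$\vt'$-orbit} is a solution, from any initial value, of
\[
g'_{t+1}=\phi_{\vt'}(g'_t,X_t),\qquad \phi_{\vt'}(y,x)=\beta'y+w_{\vt'}(x)e^{-y/2}.
\]
This is the filter \eqref{eq:filter}. Its \emph{residuals} are $\xi'_t=X_te^{-g'_t/2}$. If the data follow \eqref{eq:model}, then $(g_t)$ is a $\vt$-orbit, which we call the true orbit, and $D_t=g'_t-g_t$ satisfies
\begin{equation}\label{eq:D}
D_{t+1}=\beta'D_t+w_{\vt'}(\xi_t)(e^{-D_t/2}-1)+(\beta'-\beta)g_t+w_{\vt'-\vt}(\xi_t).
\end{equation}

The following quantities are computed at $\theta_0$, where $V_0$ has a bounded density by {\bf (ND)}:
\[
\lambda=\E\log|V_0|,\qquad \kappa_\pm=\sup\{s\ge0:\ \E|V_0|^{\pm s}\le1\},\qquad \kappa=\kappa_++\kappa_-.
\]
They are finite, because $|V_0|$ takes values on both sides of $1$. By strict convexity, $\kappa=\kappa_+>0$ if $\lambda<0$, $\kappa=\kappa_->0$ if $\lambda>0$, and $\kappa=0$ if $\lambda=0$. Moreover $\E|V_0|^{\pm s}<1$ for $0<s<\kappa_\pm$.

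The filter is monotone when $\beta b_+<0$ and $\beta b_-<0$, and then $|V_0|\ge|\beta|$. Otherwise it is folded. In that case the density of $V_0$ is positive near $0$, so $\E|V_0|^{-s}$ is finite exactly for $s<1$, and $\kappa_-<1$. When $\lambda\ne0$ we put
\[
\rho=\begin{cases}\min(\kappa,1/2)&\text{if $\lambda>0$ and the filter is folded,}\\ \min(\kappa,2)&\text{otherwise.}\end{cases}
\]

\subsection{Rates of convergence}
Let $B_n=\{\theta:\|\theta-\theta_0\|\le n^{-1/3}\}$.
\begin{Def}
An estimator $T_n=T_n(X_1,\dots,X_n)$ of $\vt$ attains the exponent $a$ at $\theta_0$ if $\sup_{\theta\in B_n}\P_\theta(\|T_n-\vt\|>n^{-a})\to0$. The optimal exponent $a^*$ is the supremum of the exponents attained by some estimator.
\end{Def}
The competing estimators may depend on $f$ and on $\theta_0$. We use the same terminology for estimators of one coordinate of $\theta$.

\section{The optimal rate and the tempered likelihood estimator}\label{sec:main}

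\subsection{The main result}
The densities of $(X_1,\dots,X_n)$ under $\P_{\theta,g}$ and $\Q_\theta$ are
\[
p_n(\theta,g)=\prod_{t=1}^nf_\mu(X_te^{-\hat g_t/2})e^{-\hat g_t/2},\qquad q_n(\theta)=\int_\R p_n(\theta,g)\varphi(g)\,dg,
\]
where $(\hat g_t)$ is the $\vt$-orbit started at $\hat g_1=g$. Since $|z|f(z)$ is bounded, $0<q_n(\theta)<\infty$ a.s., whether the filter is stable or not.

\begin{Def}
The tempered likelihood estimator is
\[
\hat\theta_n=(\hat\mu_n,\hat\vt_n)=\int_\Theta\theta\sqrt{q_n(\theta)}\,d\theta\Big/\int_\Theta\sqrt{q_n(\theta)}\,d\theta .
\]
\end{Def}

\begin{Theo}\label{th:main}
Assume {\bf (F)} and {\bf (ND)}.
\begin{enumerate}
\item[(i)] If $\lambda<0$, or if $\lambda>0$ and the filter is monotone, then $a^*=\max(1/2,1/\kappa)$.
\item[(ii)] If $\lambda=0$, then $a^*=\infty$.
\item[(iii)] If $\lambda>0$ and the filter is folded, then $1<1/\kappa\le a^*\le\max(2,1/\kappa)$.
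\end{enumerate}
In all cases $\hat\vt_n$ attains every exponent $a<a^*$. If $\lambda\ne0$, no coordinate of $\vt$ can be estimated with an exponent larger than $1/\rho$, and the optimal exponent for $\mu$ is $1/2$, every smaller one being attained by $\hat\mu_n$.
\end{Theo}

The proof rests on knowing which pairs of parameters can be told apart. The first proposition, proved in Section \ref{sec:lower}, describes pairs that cannot.

\begin{Prop}\label{pr:close}
Let $\epsilon_n=n^{-a}$ with $a>1/\rho$ if $\lambda\ne0$, and $\epsilon_n=\exp(-n^{3/4})$ if $\lambda=0$. If $\theta_n\in B_n$, $\|\vt'_n-\vt_n\|\le\epsilon_n$ and $\mu'_n-\mu_n=o(n^{-1/2})$, then
\[
d_n(\P_{\theta_n},\P_{\theta'_n})\to0\qquad\text{and}\qquad d_n(\Q_{\theta_n},\Q_{\theta'_n})\to0 .
\]
\end{Prop}

Given $R>0$, say that $\theta$ and $\theta'$ are \emph{$m$-separated} if some event $A\in\sigma(X_1,\dots,X_m)$ satisfies $\P_{\theta,g}(A)\ge3/4$ and $\P_{\theta',g}(A)\le1/4$ for all $|g|\le R$. This relation is symmetric. The value of $R$ is fixed by the next lemma.

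\begin{lem}\label{lem:amp}
One can choose $R,c,C$, depending only on $f$ and $\Theta$, so that any $m$-separated $\theta,\theta'\in\Theta$ satisfy $\E_{\Q_\theta}\sqrt{q_n(\theta')/q_n(\theta)}\le Ce^{-cn/m}$ for $n\ge m$.
\end{lem}

\begin{lem}\label{lem:mom}
There are a neighborhood $\cV$ of $\theta_0$ and a constant $C$ such that any $\theta\in\cV$ and $\theta'\in\Theta$ with $\|\theta-\theta'\|\ge Cm^{-1/2}$ are $m$-separated.
\end{lem}

The second proposition, proved in Section \ref{sec:words}, is the source of the fast rates.

\begin{Prop}\label{pr:sep}
For every $\kappa'>\kappa$ there is a neighborhood $\cV$ of $\theta_0$ such that, for all large $m$, any $\theta,\theta'\in\cV$ with $\|\vt-\vt'\|\ge m^{-1/\kappa'}$ are $m$-separated.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\lambda\neq0$ and $a>1/\rho$. Move one coordinate of $\vt_0$ by $3n^{-a}$ to get $\theta'_n\in B_n$. By Proposition \ref{pr:close}, applied with an exponent in $(1/\rho,a)$, we have $d_n(\P_{\theta_0},\P_{\theta'_n})\to0$. An estimator of this coordinate attaining $a$ would distinguish the two laws. Hence $a^*\le1/\rho$. The same argument applies to $\mu$ for $a>1/2$.\\

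We turn to the estimator. Fix a sequence $\theta_n\in B_n$ and let $\mathcal B_n$ be the ball with center $\theta_n$ and radius $\epsilon_n$, as in Proposition \ref{pr:close}. Its volume is $v_n=c\epsilon_n^4$. Uniformly for $\theta'\in\mathcal B_n$,
\[
\Q_{\theta_n}\big(q_n(\theta')<q_n(\theta_n)/4\big)\le\tfrac43\,d_n(\Q_{\theta_n},\Q_{\theta'})\to0 .
\]
By Fubini's theorem and Markov's inequality, with $\Q_{\theta_n}$-probability tending to one,
\begin{equation}\label{eq:half}
q_n(\theta')\ge q_n(\theta_n)/4\quad\text{on a subset of $\mathcal B_n$ of volume at least }v_n/2 .
\end{equation}
Let $\mathcal P_n$ be the probability on $\Theta$ with density proportional to $\sqrt{q_n}$. Take $m=\lceil n^{1-\eta}\rceil$ with $\eta>0$ small if $\lambda\ne0$, and $m=\lceil n^{1/5}\rceil$ if $\lambda=0$. In both cases $\log(1/v_n)=o(n/m)$. Suppose that every point of a set $F_n\subset\Theta$ is $2m$-separated from $\theta_n$. Lemma \ref{lem:amp} bounds the mean of $\int_{F_n}\sqrt{q_n(\theta')/q_n(\theta_n)}\,d\theta'$ by $Ce^{-cn/m}$, and \eqref{eq:half} bounds the integral over $\Theta$ from below by $v_n/4$. Therefore
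\begin{equation}\label{eq:conc}
\mathcal P_n(F_n)\le\exp(-n^c)
\end{equation}
with probability tending to one under $\Q_{\theta_n}$, and also under $\P_{\theta_n}$ by Lemma \ref{lem:stat}. As $\Theta$ is bounded, $F_n$ then contributes at most $C\exp(-n^c)$ to the mean $\hat\theta_n$ of $\mathcal P_n$. We apply this three times.

(a) Let $\lambda\ne0$ and $a<1/2$. For small $\eta$, Lemma \ref{lem:mom} allows $F_n=\{\|\theta'-\theta_n\|\ge n^{-a}\}$. So $\hat\theta_n$ attains every exponent below $1/2$.

(b) Let $a<1/\kappa$ and $F_n=\{\|\vt'-\vt_n\|\ge n^{-a}\}$. We can choose $\kappa'>\kappa$, and $\eta$ if $\lambda\neq0$, such that $m^{-1/\kappa'}\le n^{-a}$. The points of $F_n$ in the neighborhood of Proposition \ref{pr:sep} are $m$-separated from $\theta_n$ by that proposition, and the others by Lemma \ref{lem:mom}. So $\hat\vt_n$ attains every exponent below $1/\kappa$. Together with (a) and $a^*\le1/\rho$, this proves (i), (ii) and (iii).

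(c) Let $\lambda\ne0$ and $a<a^*$, with the same $F_n$. Some estimator $T_m$ attains an exponent $a'>a$. Take $\eta<1/3$ with $(1-\eta)a'>a$, and let $\theta'\in F_n$. If $\|\theta'-\theta_n\|\ge n^{-1/3}$, Lemma \ref{lem:mom} applies. Otherwise $\theta_n$ and $\theta'$ both lie in $B_m$, and $\|\vt'-\vt_n\|>2m^{-a'}$. By Lemma \ref{lem:stat}, the block $(X_{m+1},\dots,X_{2m})$ has the stationary law up to $o(1)$ in total variation, for any initial value in $[-R,R]$. So the event
\[
\{\|T_m(X_{m+1},\dots,X_{2m})-\vt_n\|\le m^{-a'}\}
\]
shows that the two points are $2m$-separated. Hence \eqref{eq:conc} holds, and $\hat\vt_n$ attains every exponent below $a^*$.
\end{proof}

\subsection{Forecasting}
When $\lambda>0$ the filter does not recover the volatility, even if $\theta_0$ is known. The relevant target is then the conditional density of $X_t$ given $X_1,\dots,X_{t-1}$. Let $p^0_n$ be the density of $(X_1,\dots,X_n)$ under $\P_{\theta_0}$, and let $\bar q_n$ be the average of $q_n(\theta)$ over $\Theta$. Let $h_t^2$ be one minus the Hellinger affinity between the forecast $\bar q_t/\bar q_{t-1}$ and the ideal forecast $p_t^0/p^0_{t-1}$, seen as densities of $X_t$. The argument below is the usual one for mixture forecasts \cite{barron}.

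\begin{Theo}\label{th:forecast}
Assume {\bf (F)} and {\bf (ND)}. Under $\P_{\theta_0}$, the sum $\sum_{t\le n}h_t^2$ is $O_P(\log n)$ if $\lambda\neq0$ and $O_P(n^{3/4})$ if $\lambda=0$.
\end{Theo}
\begin{proof}
The process $M_n=(\bar q_n/p_n^0)^{1/2}\prod_{t\le n}(1-h_t^2)^{-1}$ is a positive martingale with mean one, and $\sum_{t\le n}h_t^2\le\log M_n+\frac12\log(p^0_n/\bar q_n)$. We have $\Q_{\theta_0}(q_n(\theta_0)<p_n^0/n)\le1/n$. By \eqref{eq:half} and Lemma \ref{lem:stat}, $\bar q_n\ge cv_np_n^0/n$ with $\P_{\theta_0}$-probability tending to one.
\end{proof}

\section{Parameters that cannot be distinguished}\label{sec:lower}

This section proves Proposition \ref{pr:close}. We drop the index $n$ from the parameters and treat the two assertions together. The densities $(\pi,\pi')$ of $g_1$ are either $(\pi_\theta,\pi_{\theta'})$ or $(\varphi,\varphi)$, and $\P,\P'$ are the corresponding laws.

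If $\vt'=\vt$, the observations are the same function of $(g_1,\xi_1,\dots,\xi_n)$ under both laws. The initial laws merge by Lemma \ref{lem:stat}. The laws of $(\xi_t)_{t\le n}$ merge too, since by {\bf (F)} the Hellinger distance between $f_\mu$ and $f_{\mu'}$ is $O(|\mu-\mu'|)$. We may therefore assume that $\mu'=\mu$ and $\vt'=\vt+\epsilon u$, with $\epsilon=\epsilon_n$ and $\|u\|\le1$.

\subsection{A change of initial value}
On an event $G$ depending on $(g_1,X_1,\dots,X_n)$ we shall construct a $\vt'$-orbit $(g'_t)$. For fixed observations the map $g_1\mapsto g_1'$ will be injective, and piecewise the restriction of a diffeomorphism with derivative $J$. Put
\[
\cR=\frac{\pi'(g_1')\,p_n(\theta',g_1')}{\pi(g_1)\,p_n(\theta,g_1)}\,|J| .
\]
The change of variables formula gives
\begin{equation}\label{eq:cv}
\P'(A)\ge\E[\cR1_G1_A]\quad\text{for all }A\in\sigma(X_1,\dots,X_n).
\end{equation}
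Thus $\E[\cR1_G]\le1$ and $d_n(\P,\P')\le\E(1-\cR1_G)^+$. It is enough to arrange that $\P(G)\to1$ and that $\cR\to1$ in probability.

Write \eqref{eq:D} as $D_{t+1}=F_t(D_t)+\epsilon U_t$, where
\[
F_t(y)=\beta'y+w_{\vt'}(\xi_t)(e^{-y/2}-1),\qquad U_t=u_0g_t+w_u(\xi_t).
\]
When $|g_t|\vee|\xi_t|\le L$ we have
\begin{equation}\label{eq:Fprime}
|U_t|\le C_0L,\qquad |F_t'(y)-V_t|\le CL(|y|+\epsilon)\quad\text{for }|y|\le1 .
\end{equation}
If $\lambda\ne0$, fix $s\in(1/a,\rho)$ and $0<c_1<as-1$. If $\lambda=0$, put $s=c_1=1$. In each case below we define variables $\Delta_t\ge\epsilon$ and set
\[
G=\Big\{\max_{t\le n}|g_t|\vee|\xi_t|\le L,\quad\sum_{t\le n}\Delta_t^s\le n^{-c_1}\Big\}.
\]
On $G$ we have $\max_t\Delta_t\le n^{-c_1/s}$.

\subsection{The shadowing orbit}
\emph{Case $\lambda<0$.} Let $\varrho_t=|V_t|+\eta$, with $\eta>0$ so small that $\E\varrho_t^s\le1-c$ for $\theta$ near $\theta_0$. Define
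\[
H_1=1,\qquad H_{t+1}=1+\varrho_tH_t,\qquad\Delta_t=L^2\epsilon H_t .
\]
Then $\E H_t^s\le C$, by subadditivity if $s\le1$ and by Minkowski's inequality if $s>1$. So $\P(G)\to1$. We take $g_1'=g_1$ and $J=1$. On $G$, \eqref{eq:Fprime} gives $|F'_t(y)|\le\varrho_t$ for $|y|\le C\Delta_t$. By induction $|D_t|\le C_0L\epsilon H_t\le C\Delta_t$.\\

\emph{Case $\lambda=0$.} We use the same construction with $\varrho_t=|V_t^0|+n^{-0.3}$, where $V_t^0=\beta_0-(\gamma_0Z_t+\delta_0|Z_t|)/2$. As $\theta\in B_n$, the bound $|F_t'(y)|\le\varrho_t$ remains valid on $G$. Since $V_t^0$ has a bounded density, $\log\varrho_t$ has mean $O(n^{-0.3}\log n)$ and bounded variance. By Kolmogorov's inequality, $\max_{t\le n}H_t\le\exp(n^{0.71})$ with probability tending to one. So again $\P(G)\to1$.\\

\emph{Case $\lambda>0$.} Let $\varrho_t=(1+\eta)/|V_t|$, with $\eta\in(0,1)$ so small that $\E\varrho_t^s\le1-c$ for $\theta$ near $\theta_0$. Define
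\[
H_{n+1}=1,\qquad H_t=1+\varrho_tH_{t+1},\qquad\Delta_t=L^2\epsilon H_{t+1}(1+V_t^{-2}).
\]
The variables $H_{t+1}$ and $V_t$ are independent. Moreover $\E|V_t|^{-2s}\le C$, because either the filter is monotone or $s<1/2$. Hence $\E\Delta_t^s\le CL^{2s}\epsilon^s$ and $\P(G)\to1$.

On $G$ we put $D_{n+1}=0$ and solve $F_t(D_t)=y_t:=D_{t+1}-\epsilon U_t$ backwards. Assume that $|y_t|\le C_0L\epsilon H_{t+1}$, which is true for $t=n$. On the interval $|y|\le2|y_t|/|V_t|$ we have $|y|\le C\Delta_t$, and \eqref{eq:Fprime} gives
\begin{equation}\label{eq:dist}
F_t'(y)=V_t\,(1+O(\Delta_t)).
\end{equation}
As $F_t(0)=0$, there is a unique solution $D_t$ in this interval, and $|D_t|\le\varrho_t|y_t|$. Therefore $|y_{t-1}|\le C_0L\epsilon H_t$, and the induction continues.

The orbit $g'_t=g_t+D_t$ ends at $g_{n+1}$, and $F'_t(D_t)$, which is the derivative of $\phi_{\vt'}(\cdot,X_t)$ at $g_t'$, has the sign of $V_t$. The maps $\phi_\vt(\cdot,X_t)$ and $\phi_{\vt'}(\cdot,X_t)$ have strictly monotone derivatives. Each is thus injective on the set where its derivative has a given sign. It follows that $g_1'$ determines $g_{n+1}$ and the signs of $V_1,\dots,V_n$, hence $g_1$. When these signs are fixed, $g_1\mapsto g_1'$ is a composition of monotone branches of the $\phi_\vt(\cdot,X_t)$ and of inverse branches of the $\phi_{\vt'}(\cdot,X_t)$. Its derivative is $J=\prod_{t\le n}V_t/F_t'(D_t)$.

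\subsection{The likelihood ratio}
In all cases $|D_t|\le C\Delta_t$ on $G$. By Lemma \ref{lem:stat}, $\pi'(g_1')/\pi(g_1)\to1$ in probability. So $\log\cR=\sum_{t\le n}\Gamma_t+o_P(1)$, where
\[
\Gamma_t=\log\frac{f_\mu(\xi_te^{-D_t/2})e^{-D_t/2}}{f_\mu(\xi_t)}-1_{\{\lambda>0\}}\log\frac{F_t'(D_t)}{V_t}.
\]
By {\bf (F)} and \eqref{eq:dist}, $|\Gamma_t|\le L^C\Delta_t$ on $G$. If $s\le1$, then $\sum_t\Delta_t\le n^{-c_1}$ on $G$ and the proof is complete.

Let $1<s<2$, so that $\sum_t\Delta_t^2\le n^{-c_1}$ on $G$. Put $\psi(x)=-\frac12(1+xf'_\mu(x)/f_\mu(x))$. The variable $\psi(\xi_t)$ is centered with bounded variance. If $\lambda<0$, then $\Gamma_t=\psi(\xi_t)D_t+O(L^C\Delta_t^2)$ on $G$. Here $D_t$ is predictable and $\sum_tD_t^2\to0$ in probability. Stopping the martingale $\sum_t\psi(\xi_t)D_t$ before $\sum_tD_t^2$ exceeds a small constant shows that it tends to $0$ in probability, as required.

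There remains the case $\lambda>0$ and $s>1$. The filter is then monotone and $|V_t|\ge|\beta|$. On $G$,
\begin{gather*}
\Gamma_t=\zeta_tD_t+\epsilon\zeta'_t+O(L^C\Delta_t^2),\qquad D_{t+1}=V_tD_t+\epsilon U_t+O(L^C\Delta_t^2),\\
\text{where}\qquad\zeta_t=\psi(\xi_t)-\frac{W_t}{4V_t},\qquad \zeta'_t=\frac{w_u(\xi_t)/2-u_0}{V_t}.
\end{gather*}
Define $A_{n+1}=0$ and $A_t=(A_{t+1}-U_t)/V_t$. On $G$,
\[
\sum_{t\le n}|D_t-\epsilon A_t|\le L^C\sum_{j\le n}\Delta_j^sK_j,\qquad K_j=\sum_{t\le j}|V_t\cdots V_{j-1}|^{-1}.
\]
The variable $K_j$ is independent of $\Delta_j$, and its mean is bounded since $\E|V_t|^{-1}\le1-c$. The right hand side is thus $O_P(n^{-c_1})$. Hence $\log\cR=\epsilon S_n+o_P(1)$, with $S_n=\sum_{t\le n}(\zeta_tA_t+\zeta'_t)$.

\begin{lem}\label{lem:vbe}
We have $\E|S_n-\E S_n|^s\le Cn$.
\end{lem}

As $n\epsilon^s\to0$, this gives $\log\cR=\epsilon\E S_n+o_P(1)$. Since $\E[\cR1_G]\le1$, necessarily $\limsup_n\epsilon\E S_n\le0$. But $S_n$ is linear in $u$, and the whole argument applies to $-u$. So $\epsilon\E S_n\to0$ and $\cR\to1$ in probability. Proposition \ref{pr:close} is proved.\hfill$\square$

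\section{Forbidden words and estimation with unknown innovations}\label{sec:words}

\subsection{Tame orbits}
Let $\Theta'$ be the projection of $\Theta$ on the coordinates $\vt$. An orbit is \emph{tame} if $|g'_t|\vee|\xi'_t|\le L_n$ for $1\le t\le n$. By \eqref{eq:tail} the true orbit is tame with probability tending to one. We now exhibit patterns of innovations that prevent a wrong parameter from having any tame orbit.

A \emph{word} is a finite sequence of real numbers, called letters. Our sets of words are measurable and prefix free: no word is a proper beginning of another. The probability of such a set is the probability that $\xi_1,\xi_2,\dots$ begins with one of its words.

Fix constants $\iota,c,C>0$ and a sign $i\in\{+,-\}$. Given the true value $\vt$, a set of words $\cW$ \emph{traps} $\vt'$ if the following holds for every $\vt'$-orbit. Whenever $|g_t|\vee|g'_t|\le\iota$ and $(\xi_t,\dots,\xi_{T-1})\in\cW$, we have
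\begin{equation}\label{eq:trap}
|g_T|+|g'_T|\le C\qquad\text{and}\qquad b'_ie^{-D_T/2}-b_i\le-c .
\end{equation}

\begin{lem}\label{lem:trap}
Fix $\iota,c,C,\eta>0$. For large $n$ the following holds for all $\theta\in\Theta$. Let $\cW$ be a set of words of length at most $C\log n$, with probability at least $n^{-1+\eta}$, which traps every point of a set $\mathcal C\subset\Theta'$. Then, outside an event of probability at most $\exp(-n^{\eta/2})$ depending only on $\xi_1,\dots,\xi_n$, either the true orbit is not tame or no point of $\mathcal C$ has a tame orbit.
\end{lem}
\begin{proof}
Put $k=\lceil2\log L/\log(1/\beta_*)\rceil$. Before each word of $\cW$ write $k$ letters of modulus at most $e^{-2L}$. After it write a letter of sign $i$ and modulus in $[K\log L,K\log L+1]$, then a letter in $[1,2]$. The constant $K$ is chosen below.

Suppose that the innovations spell such an extended word and that both orbits are tame. During the first $k$ letters $|X_t|\le e^{-3L/2}$, so each orbit is multiplied at each step by its own $\beta$, up to an error $O(e^{-L})$. Afterwards both are $O(1/L)$, hence at most $\iota$, and \eqref{eq:trap} holds at the end of the word of $\cW$. Then
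\[
D_{T+1}=\beta'g'_T-\beta g_T+(b'_ie^{-D_T/2}-b_i)|\xi_T|\le-4\log L
\]
if $K$ is large enough. It follows that $|\xi'_{T+1}|=|\xi_{T+1}|e^{-D_{T+1}/2}\ge L^2$, a contradiction.

By {\bf (F)}, the added letters multiply the probability by at least
\[
\exp\big(-CL\log L-C(\log L)^{\nu'}\big)=n^{-o(1)}.
\]
There are at least $cn/\log n$ disjoint time slots, each of which begins with an extended word independently, with probability at least $n^{-1+\eta-o(1)}$.
\end{proof}

\subsection{Words that magnify an error on the parameter}
The next lemma is the core of the paper. Its words contract, then leave three letters free, then expand.

\begin{lem}\label{lem:word}
Let $\kappa'>\kappa$. There are a neighborhood $\cV$ of $\theta_0$ and constants $\epsilon_0,\iota,c,C>0$ with the following property. To every $\theta^\circ\in\cV$, $0<\epsilon\le\epsilon_0$ and unit vector $u\in\R^3$ one can associate a set of words $\cW$ and a sign $\varsigma_0\in\{-1,1\}$ such that:
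\begin{enumerate}
\item[(a)] the words have length at most $C\log(1/\epsilon)$, and $\cW$ has probability at least $c\epsilon^{\kappa'}$ under every $\theta\in\cV$;
\item[(b)] if $\varsigma\in\{-1,1\}$, if the true value satisfies $\|\vt-\vt^\circ\|\le\epsilon$, and if $\|\vt'-\vt-\varsigma\epsilon u\|\le\iota\epsilon$, then for every $\vt'$-orbit the conditions $|g_{t_0}|\vee|g'_{t_0}|\le\iota$ and $(\xi_{t_0},\dots,\xi_{T-1})\in\cW$ imply
\[
|g_T|\le C\qquad\text{and}\qquad c\le\varsigma\varsigma_0D_T\le1 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: blocks.} Put $s_\pm=\kappa_\pm+(\kappa'-\kappa)/2$, so that $s_++s_-=\kappa'$. At $\theta_0$ we have $\E|V_0|^{\pm s_\pm}>1$. Choose a compact set $K$ of letters on which $V_0\ne0$ and $\E[|V_0|^{\pm s_\pm}1_K(\xi_0)]\ge e^c>1$ for both signs. Split $K^\ell$ into $O(\ell)$ pieces according to the interval $(j,j+1]$ that contains $\pm\log|V_1\cdots V_\ell|$. One piece has a probability $p$ with $pe^{s_\pm(j+1)}\ge e^{c\ell}/(C\ell)$. For large $\ell$ this gives $p>e^{-s_\pm j}$, and in particular $j\ge1$.

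By inner regularity we obtain numbers $\Lambda_\pm=e^j>1$ and compact sets $S_\pm\subset K^\ell$, of probability larger than $\Lambda_\pm^{-s_\pm}$, on which $|V_1\cdots V_\ell|^{\pm1}>\Lambda_\pm$. These inequalities are strict. So there are a compact neighborhood $\cV$ of $\theta_0$, on which {\bf (ND)} holds, and constants $\eta_0,M>0$ such that on $S_\pm$
\begin{equation}\label{eq:block}
M^{-1}\le|V_t+e_t|\le M,\qquad\prod_{t=1}^\ell|V_t+e_t|^{\pm1}\ge\Lambda_\pm ,
\end{equation}
whenever $V_t$ is computed at a point of $\cV$ and $|e_t|\le\eta_0$. Give each letter the density $\inf_{\theta\in\cV}f_\mu$, and call \emph{mass} the resulting measure of a set of words. It is a lower bound for the probability under any $\theta\in\cV$. If $\cV$ is small, $S_\pm$ has mass at least $\Lambda_\pm^{-s_\pm}$.\\

\emph{Step 2: the words.} From now on $\beta$, $b_\pm$, $W_t$ and $V_t$ are computed at $\vt^\circ$. Let $\tau\in(0,1)$ be a constant to be chosen, with $\epsilon_0<\tau$, and put $N_\pm=\lceil\log(1/\epsilon)/\log\Lambda_\pm\rceil$. After a shift of time, the words consist of:
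\begin{itemize}
\item $N_-$ blocks from $S_-$, at times $t_0,\dots,0$;
\item three letters $\xi_1,\xi_2,\xi_3$ in $K_0=\{1\le|x|\le2\}$;
\item blocks from $S_+$, at times $4,\dots,T-1$, stopped after the first block for which $|\Pi_T|\ge\tau/\epsilon$, where $\Pi_t=V_4\cdots V_{t-1}$.
\end{itemize}
The last part has at most $N_+$ blocks, so its mass is at least $\Lambda_+^{-s_+N_+}$. It does not depend on the earlier letters. All letters are bounded, so $|g_t|\le C$ along the word. Define
\begin{gather*}
g^\circ_{t_0}=0,\quad g^\circ_{t+1}=\beta g^\circ_t+W_t,\qquad U_t=u_0g^\circ_t+w_u(\xi_t),\\
A_{t_0}=0,\quad A_{t+1}=V_tA_t+U_t,\qquad \Psi=A_4+\sum_{t=4}^{T-1}U_t/\Pi_{t+1}.
\end{gather*}
These quantities depend only on the word and on $(\vt^\circ,u)$. By \eqref{eq:block}, $A_1$ and $\sum_t|U_t/\Pi_{t+1}|$ are bounded, independently of $\epsilon$ and $\tau$.\\

\emph{Step 3: linearization.} We write $o(1)$ for quantities that tend to $0$ uniformly as $\iota,\epsilon_0\to0$. The constants $C$ in this step do not depend on $\tau$. We have $g_t-g_t^\circ=o(1)$. As long as $|D_t|\le1$, equation \eqref{eq:D} therefore gives
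\[
D_{t+1}=(V_t+e_t)D_t+\varsigma\epsilon\,(U_t+o(1)),\qquad|e_t|\le C(|D_t|+\epsilon).
\]
In the first part of the word, as long as the $|e_t|$ are at most $\eta_0$, products of $j$ consecutive factors $V_t+e_t$ are bounded by $C\varrho^j$ for some $\varrho<1$. By induction $|D_t|\le C(\iota+\epsilon)$ and $e_t=o(1)$ throughout this part. The full product is at most $\Lambda_-^{-N_-}\le\epsilon$ in modulus, so the initial difference contributes $O(\iota\epsilon)$ to $D_1$. Dropping the $e_t$ changes a product of $j$ factors by at most $Cj\varrho^j\max_t|e_t|$. Hence $D_1=\varsigma\epsilon(A_1+o(1))$, and three more steps give $D_4=\varsigma\epsilon(A_4+o(1))$.

In the last part put $\tilde D_t=D_t/(\varsigma\epsilon\Pi_t)$, so that
\[
\tilde D_{t+1}=(1+e_t/V_t)\tilde D_t+(U_t+o(1))/\Pi_{t+1}.
\]
By \eqref{eq:block} and the stopping rule, $|\Pi_t|\le C\varrho^{T-t}\tau/\epsilon$, after increasing $\varrho<1$ if necessary. Let $C_1$ be a bound for $1+|A_4|+\sum_t|U_t/\Pi_{t+1}|$. If $|\tilde D_j|\le C_1$ for $4\le j\le t$, then $|D_j|\le C\tau\varrho^{T-j}$ and
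\[
\sum_{j=4}^t|e_j/V_j|\le C\tau+C\epsilon\log(1/\epsilon).
\]
So $\tilde D_{t+1}$ differs from $A_4+\sum_{j=4}^tU_j/\Pi_{j+1}$ by at most $C\tau+o(1)$. For small $\tau$ this closes the induction, and
\begin{equation}\label{eq:DT}
D_T=\varsigma\epsilon\Pi_T\tilde D_T,\qquad|\tilde D_T-\Psi|\le C\tau+o(1),\qquad|D_T|\le C\tau\le1 .
\end{equation}

\emph{Step 4: $\Psi$ does not vanish.} Fix all letters except $\xi_1,\xi_2,\xi_3$. Then $\Psi=A_4+\chi_0+\chi_1g^\circ_4$, where $\chi_0$ and $\chi_1$ are bounded and do not depend on these three letters. Put $\omega_\pm=u_\pm/b_\pm$ and let $i_t$ be the sign of $\xi_t$. We have
\[
A_{t+1}=\beta A_t+u_0g_t^\circ+W_t(\omega_{i_t}-A_t/2).
\]
We claim that $\Psi$ is not identically zero on $K_0^3$, whatever the values of $A_1,g_1^\circ,\chi_0,\chi_1$. Suppose it is. For each sign $i_t$, the variable $W_t$ ranges over a non trivial interval.
\begin{itemize}
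\item The coefficient of $W_3$ in $\Psi$ is $\omega_{i_3}-A_3/2+\chi_1$. It vanishes, so $A_3$ does not depend on $(\xi_1,\xi_2)$.
\item The coefficient of $W_2$ in $A_3$ then vanishes for both signs $i_2$. So $\omega_+=\omega_-=:\omega$ and $A_2=2\omega$ for all $\xi_1$.
\item Now $A_3=2\beta\omega+u_0(\beta g_1^\circ+W_1)$ is constant, so $u_0=0$.
\item Finally $A_2=\beta A_1+W_1(\omega-A_1/2)=2\omega$ forces $A_1=2\omega$ and $\beta\omega=\omega$. So $\omega=0$.
\end{itemize}
Thus $u=0$, which is absurd. The integral of $\min(|\Psi|,1)$ over $K_0^3$ is therefore positive. It is a continuous function of $(\vt^\circ,u,A_1,g_1^\circ,\chi_0,\chi_1)$, which ranges over a compact set independent of $\tau$ and $\epsilon$. Hence there is $c_0>0$ such that $\{|\Psi|\ge c_0\}$ always has mass at least $c_0$ in $K_0^3$.\\

\emph{Step 5: conclusion.} Choose $\tau$, and then $\iota$ and $\epsilon_0$, so that $|\tilde D_T-\Psi|\le c_0/2$ in \eqref{eq:DT}. Split the words with $|\Psi|\ge c_0$ according to the sign of $\Pi_T\Psi$. Let $\cW$ be the class with the larger mass, and $\varsigma_0$ its sign. By Fubini's theorem this mass is at least
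\[
\tfrac12c_0\Lambda_-^{-s_-N_-}\Lambda_+^{-s_+N_+}\ge c\epsilon^{\kappa'}.
\]
On $\cW$, \eqref{eq:DT} gives $\tau c_0/2\le\varsigma\varsigma_0D_T\le1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sep}]
Apply Lemma \ref{lem:word} with an exponent $\kappa''\in(\kappa,\kappa')$, and shrink $\cV$ so that its diameter is small and at most $\epsilon_0$. Let $\theta_1,\theta_2\in\cV$ with $\vt_2=\vt_1+\epsilon u$, $\|u\|=1$ and $\epsilon\ge m^{-1/\kappa'}$. Take the words associated with $(\theta_1,\epsilon,u)$. Let $\varsigma$ be such that $\varsigma\varsigma_0$ is the sign of $b_+$ on $\cV$. Put $(\theta,\theta')=(\theta_1,\theta_2)$ if $\varsigma=1$, and $(\theta,\theta')=(\theta_2,\theta_1)$ otherwise.

When $\theta$ is the true value, Lemma \ref{lem:word} shows that $D_T$ has the sign of $b_+$ and that $c\le|D_T|\le1$. So
\[
b'_+e^{-D_T/2}-b_+=b_+(e^{-D_T/2}-1)+O(\epsilon)\le-c',
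\]
and $\cW$ traps $\vt'$. Its probability is at least $cm^{-\kappa''/\kappa'}$. Let $A$ be the event that $\vt'$ has no tame orbit for the sample $X_1,\dots,X_m$. By Lemma \ref{lem:trap} and \eqref{eq:tail}, $\P_{\theta,g}(A)\to1$. By \eqref{eq:tail}, $\P_{\theta',g}(A)\to0$. Both limits are uniform in the pair and in $|g|\le R$.
\end{proof}

\subsection{An estimator that does not use the law of the innovations}
Tameness does not involve $f$. This suggests choosing the parameter with the tamest orbit. Let $\tilde\vt_n$ be a measurable minimizer over $\Theta'$ of the continuous function
\[
\vt'\longmapsto\min_{g'_1\in\R}\ \max_{1\le t\le n}\ \big(|g'_t|\vee|X_t|e^{-g'_t/2}\big),
\]
where $(g'_t)$ is the $\vt'$-orbit started at $g_1'$. There is no tuning parameter.

\begin{Theo}\label{th:free}
Assume {\bf (F)}, {\bf (ND)} and $\delta_0>-|\gamma_0|$. Then $\tilde\vt_n$ attains every exponent $a<1/\kappa$.
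\end{Theo}

By Theorem \ref{th:main}, ignoring $f$ thus costs nothing in the exponent when $\lambda\le0$ and $\E V_0^2\ge1$, or when $\lambda>0$ and $\kappa\le1/2$.

\begin{proof}
Let $\theta\in B_n$ be the true value. If the true orbit is tame, then $\tilde\vt_n$ has a tame orbit. It is therefore enough to cover $\{\vt'\in\Theta':\|\vt'-\vt\|\ge n^{-a}\}$ by $O(\log n)$ sets to which Lemma \ref{lem:trap} applies with the same constants. By assumption there is a sign $i$ with $b_{0,i}>0$.

Take $\kappa'\in(\kappa,1/a)$ and the constants of Lemma \ref{lem:word}, with $\epsilon_0$ small. The region $n^{-a}\le\|\vt'-\vt\|\le\epsilon_0$ is covered by $O(\log n)$ balls with center $\vt+\epsilon u$ and radius $\iota\epsilon$, where $n^{-a}\le\epsilon\le\epsilon_0$ and $\|u\|=1$. For each ball use Lemma \ref{lem:word} with $\theta^\circ=\theta$ and $\varsigma=1$. If $\varsigma_0=1$, then $D_T\ge c$ and the words trap the ball. If $\varsigma_0=-1$, then $b'_ie^{-D_T/2}-b_i\ge c'$. We append a letter of sign $i$ and modulus in $[K',K'+1]$, where $K'$ is a large constant. Then $1\le D_{T+1}\le C$, and the longer words trap the ball. In both cases the probability is at least $cn^{-a\kappa'}$.

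It remains to cover the compact set $\{\vt'\in\Theta':\|\vt'-\vt_0\|\ge\epsilon_0/2\}$. Fix $\vt'$ in it, take $\vt_0$ as the true value, and start both orbits at $0$. We claim that $\Upsilon=b'_ie^{-D/2}-b_{0,i}$ is negative at the end of some word, possibly empty. If $\Upsilon>0$ after some word, one more large letter of sign $i$ makes $D$ as large as we wish, and then $\Upsilon<0$. If $\Upsilon=0$ after every word, then $b_i'=b_{0,i}$ and $D$ is always zero. Words with one letter then give $b'_\pm=b_{0,\pm}$, and words with two letters give $\beta'=\beta_0$, which is excluded. This proves the claim.

By continuity, a small box around this word traps a neighborhood of $\vt'$, for all true values near $\vt_0$ and for some $\iota>0$. Its probability is bounded below. Finitely many such neighborhoods cover the compact set.
\end{proof}

\section{Proofs of the technical lemmas}\label{sec:pr}

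\subsection{Proof of Lemma \ref{lem:stat}}
By {\bf (ND)}, for $\theta$ near $\theta_0$ the variables $W_1$ and $\beta W_0$ have uniformly bounded densities, which depend continuously on $\theta$ in $L^1$. The density $k_\theta(y)$ of $W_1+\beta W_0$ is therefore bounded and jointly continuous. For $t\ge3$ the density of $g_t$ is $\E k_\theta(y-\beta^2g_{t-2})$. The stationary law depends weakly continuously on $\theta$, and the law of $g_{t_n-2}$ under $\P_{\theta_n,g}$ converges weakly to $\pi_{\theta_0}$. This gives the continuity of $\pi_\theta(y)$ and the pointwise convergence of the densities. Scheff\'e's lemma gives convergence in total variation. Finally, for every $K$,
\[
\P_{\theta_n}(A_n)\le K\Q_{\theta_n}(A_n)+\pi_{\theta_0}(\{\pi_{\theta_0}>K\varphi\})+o(1),
\]
and the middle term tends to $0$ as $K\to\infty$.

\subsection{Proof of Lemma \ref{lem:amp}}
Cut the sample into $N=\lfloor n/m\rfloor$ blocks starting at the times $t_j=1+(j-1)m$. By \eqref{eq:model},
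\[
\sum_{j\le N}|g_{t_j}|\le C|g_1|+\sum_tv_t|Z_t|,\qquad\text{with }0\le v_t\le C\text{ and }\sum_tv_t\le CN .
\]
By convexity, $\log\E e^{v|Z_0|}\le C'v$ for $0\le v\le C$. Hence $\E_{\Q_\theta}\exp(\sum_j|g_{t_j}|)\le C^N$, uniformly on $\Theta$. We can thus choose $R$ such that, with probability at least $1-e^{-N}$, at most $N/10$ of the $|g_{t_j}|$ exceed $R$.

Let $I_j$ be the indicator of the separating event in block $j$. Given the past, this block has law $\P_{\theta,g_{t_j}}$. Outside the exceptional event, the sum of the conditional means of the $I_j$ is at least $0.675N$ under $\Q_\theta$ and at most $0.35N$ under $\Q_{\theta'}$. By Azuma's inequality, $B=\{\sum_jI_j>N/2\}$ satisfies $\Q_\theta(B^c)+\Q_{\theta'}(B)\le Ce^{-cN}$. By the Cauchy--Schwarz inequality, the affinity is at most $\Q_\theta(B^c)^{1/2}+\Q_{\theta'}(B)^{1/2}$.

\subsection{Proof of Lemma \ref{lem:mom}}
As in \cite{zaffaroni,hl}, we use moments of $Y_t=\log X_t^2=\mu+g_t+\log Z_t^2$. The autocovariances of $(Y_t)$ may vanish, so we first construct an instrument: a compactly supported Lipschitz function $\chi_0=\chi(X_{-k},\dots,X_0)$ with $\Cov_{\theta_0}(Y_1,\chi_0)\ne0$.

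Here $L$ is a free parameter tending to infinity and $k=\lceil2\log L/\log(1/\beta_*)\rceil$. For $I=[1,2]$ or $I=[3,4]$ let
\[
A_I=\{|X_t|\le e^{-2L}\text{ for }-k\le t<0,\ X_0\in I\}.
\]
Requiring $g_{-k}$ to be bounded, $|\xi_t|\le ce^{-2L}$ for $-k\le t<0$, and $\xi_0$ to be near the middle of $I$, we see that $\P_{\theta_0}(A_I)\ge e^{-CL\log L}$. By \eqref{eq:tail} and $\nu>1$, the event $\{\max_{-k\le t\le0}|g_t|>L\}$ has probability $o(\P_{\theta_0}(A_I)^2)$. On the rest of $A_I$ we have $g_0=o(1)$ and $g_1=b_{0,+}X_0+o(1)$. By the Cauchy--Schwarz inequality, $\E[g_1\mid A_I]$ is within $o(1)$ of the interval $b_{0,+}I$. For large $L$ the two conditional means differ, so $\Cov(Y_1,1_{A_I})=\Cov(g_1,1_{A_I})\ne0$ for one of the two intervals. We fix such an $L$ and take for $\chi$ a Lipschitz approximation of this indicator.

Let $i_t\in\{-1,1\}$ be the sign of $X_t$, and put
\[
\Phi_t=(Y_t,\ Y_t^2,\ Y_{t+1}Y_t,\ Y_{t+1}i_t,\ \chi_t,\ Y_{t+1}\chi_t,\ Y_{t+2}\chi_t),\qquad M(\theta)=\E_\theta\Phi_0 .
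\]
The function $M$ is continuous. Write $W_0=c_+Z_0^++c_-Z_0^-$, where $c_\pm=b_\pm e^{\mu/2}$. For every $\theta\in\Theta$,
\begin{align*}
\Cov(Y_2,\chi_0)&=\beta\Cov(Y_1,\chi_0),\\
\Cov(Y_1,i_0)&=\Cov(W_0,i_0),\\
\Cov(Y_1,Y_0)&=\beta(\Var Y_0-\Var\log Z_0^2)+\Cov(W_0,\log Z_0^2),\\
\E Y_0&=\mu+\E W_0/(1-\beta)+\E\log Z_0^2 .
\end{align*}
The first equation gives $\beta$ when $M(\theta)$ is near $M(\theta_0)$. The next two form a linear system in $(c_+,c_-)$, which is invertible. Indeed, the row $\Cov(Z_0^\pm,i_0)$ has entries of opposite signs. Subtracting a multiple of it from the other row gives $\Cov(Z_0^\pm,\log Z_0^2-\E[\log Z_0^2\mid i_0])$, whose two entries are positive. The last equation gives $\mu$. So $\theta$ is a smooth function of $M(\theta)$ whenever $M(\theta)$ is near $M(\theta_0)$. As $\Theta$ is bounded, we conclude that
\[
\|\theta-\theta'\|\le C\|M(\theta)-M(\theta')\|\qquad\text{for $\theta$ near $\theta_0$ and all }\theta'\in\Theta .
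\]

Changing $g_j$ while keeping the innovations leaves the signs unchanged, and changes $Y_t$, $t\ge j$, by $\beta^{t-j}$ times the same amount. For given signs, $\chi$ is a Lipschitz function of the $Y_t$, and the $Y_t$ have bounded moments of all orders. So the biases and the autocovariances of $(\Phi_t)$ decay geometrically, uniformly in $\theta\in\Theta$ and $|g|\le R$. The empirical mean $\bar\Phi_m$ computed from $X_1,\dots,X_m$ therefore satisfies $\E_{\theta,g}\|\bar\Phi_m-M(\theta)\|^2\le C/m$. By Chebyshev's inequality, the event $\{\|\bar\Phi_m-M(\theta)\|<\|M(\theta)-M(\theta')\|/2\}$ separates $\theta$ and $\theta'$.

\subsection{Proof of Lemma \ref{lem:vbe}}
We use the inequality of von Bahr and Esseen \cite{vbe}: $\E|\sum_jT_j|^s\le2\sum_j\E|T_j|^s$ for independent centered variables and $1\le s\le2$. It applies directly to $\sum_t(\zeta'_t-\E\zeta'_t)$. For the other sum we expand
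\[
A_t=-\sum_{k=0}^{n-t}\frac{u_0g_{t+k}+w_u(\xi_{t+k})}{V_t\cdots V_{t+k}},\qquad g_{t+k}=\beta^{t+k-1}g_1+\sum_{j=1}^{t+k-1}\beta^{j-1}W_{t+k-j}.
\]
Recall that $\|V_t^{-1}\|_s\le1-c$, that $|V_t|\ge|\beta|$, and that $g_1$, $\zeta_t$ and $\xi_t$ have bounded moments of all orders. The terms of $\sum_t\zeta_tA_t$ that contain $g_1$ therefore have a bounded total $L^s$ norm. The others can be written as $\sum_{k,j\ge0}\sum_tT_{t,k,j}$, where $j=0$ corresponds to $w_u(\xi_{t+k})$. The variable $T_{t,k,j}$ depends only on the $\xi_l$ with $|l-t|\le k+j$. It is a product of independent factors, of which at most three differ from $V_l^{-1}$. So $\|T_{t,k,j}\|_s\le C\varrho^{k+j}$ for some $\varrho<1$. For fixed $(k,j)$, split the values of $t$ into residue classes modulo $2(k+j)+1$. The terms within one class are independent, so
\[
\Big\|\sum_t(T_{t,k,j}-\E T_{t,k,j})\Big\|_s\le C(k+j+1)\varrho^{k+j}n^{1/s}.
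\]
Summing over $k$ and $j$ proves the lemma.

\end{document}
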